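\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cL {\mathcal L}
\def \val {\mathrm{val}}

\begin{document}
\title{A Waist Inequality for Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K \subset \RR^n$ be a convex body of volume one whose covariance matrix is scalar. We prove that every continuous map $f: K \to \RR^k$ has a fiber whose $(n-k)$-dimensional volume is at least
$$ \left( \frac{c}{\min\{ k, \, \log (en/k) \}} \right)^{k/2}, $$
where $c>0$ is a universal constant. This gives a bound independent of the dimension in every codimension $k$, and extends the Kannan--Lov\'asz--Simonovits inequality from hypersurfaces to fibers of arbitrary maps. For every convex body, an orthogonal projection minimizes the volume of the largest fiber, up to a factor depending only on $k$. For subgaussian bodies we obtain the optimal order $c^k$. These results follow from a general principle: for log-concave measures, Poincar\'e and logarithmic Sobolev inequalities imply waist inequalities in all codimensions.
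\end{abstract}

\section{Introduction}
\label{sec1}

Two examples set the stage. Let $1 \leq k \leq n$, and let $G$ and $Z$ be standard gaussian random vectors in $\RR^n$ and $\RR^k$, respectively. For a closed set $M \subset \RR^n$ write $d_M(x)$ for the Euclidean distance from $x$ to $M$. If $M$ is the kernel of a linear map onto $\RR^k$, then $d_M(G)$ is distributed like $|Z|$. Gromov's waist theorem \cite{gromov} says that an arbitrary continuous map $f: \RR^n \to \RR^k$ has a fiber $M = f^{-1}(t)$ which is at least as large:
\begin{equation}
Prob \{ d_M(G) \leq r \} \geq Prob \{ |Z| \leq r \} \qquad \text{for all } r > 0.
\label{gauss}
\end{equation}

The second example is the cube. The size of a fiber will be measured by its lower Minkowski content,
$$ Vol^*_{n-k}(M) = \liminf_{r \to 0^+} \frac{Vol_n(M + r D^n)}{Vol_k(r D^k)}, $$
where $D^n$ is the Euclidean unit ball. For a convex body $K \subset \RR^n$, its waist in codimension $k$ is
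$$ W_k(K) = \inf_{f} \, \sup_{t \in \RR^k} Vol^*_{n-k}(f^{-1}(t)), $$
the infimum being over all continuous $f: K \to \RR^k$. Klartag \cite{K_waist} deduced from (\ref{gauss}) that $W_k([0,1]^n) = 1$. In both examples a linear map is optimal, and the answer does not involve $n$.

\smallskip The central limit theorem for convex sets \cite{K_clt} shows that convexity alone forces gaussian behavior under most linear maps of small rank. Our subject is the extent to which it forces the behavior (\ref{gauss}) under all continuous maps. A random vector, or its law, is called log-concave if it has a density $e^{-V}$ with $V: \RR^n \to \RR \cup \{ +\infty \}$ convex. It is isotropic if it has mean zero and identity covariance. Put
$$ \tau_{n,k} = \min \left\{ k, \, \log \frac{en}{k} \right\}. $$

\begin{theorem} Let $1 \leq k \leq n$, let $X$ be an isotropic, log-concave random vector in $\RR^n$, and let $f: \RR^n \to \RR^k$ be continuous. Then $f$ has a fiber $M$ such that
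$$ Prob \{ d_M(X) \leq r \} \geq c^k \, Prob \left\{ \sqrt{\tau_{n,k}} \, |Z| \leq r \right\} \qquad \text{for all } r > 0, $$
where $c > 0$ is a universal constant.
\label{thm_main}
\end{theorem}

Since $\tau_{n,k} \leq k$, the right-hand side is bounded from below independently of $n$. Letting $r$ tend to zero, we determine the waist of an arbitrary convex body up to a factor that depends only on the codimension.

\begin{theorem} Let $1 \leq k \leq n$ and let $K \subset \RR^n$ be a convex body. Let $\sigma_1^2 \geq \ldots \geq \sigma_n^2$ be the eigenvalues of the covariance matrix of the uniform distribution on $K$. Then
$$ \left( \frac{c}{\sqrt{\tau_{n,k}}} \right)^k \frac{Vol_n(K)}{\sigma_1 \cdots \sigma_k} \leq W_k(K) \leq C^k \, \frac{Vol_n(K)}{\sigma_1 \cdots \sigma_k}, $$
and the upper bound is witnessed by an orthogonal projection. In particular, if $K$ has volume one and a scalar covariance matrix, then $W_k(K) \geq (c / \sqrt{\tau_{n,k}})^k$. Here, $c, C > 0$ are universal constants.
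\label{thm_body}
\end{theorem}

We also find a fiber which is close to most of the mass. Gromov calls this phenomenon concentration of maps. For comparison, two typical points are at distance of order $\sqrt{n}$.

\begin{theorem} Under the assumptions of Theorem \ref{thm_main}, the map $f$ has a fiber $M$ such that
$$ Prob \left\{ d_M(X) \leq C \min \big\{ k, \sqrt{k \log (en)} \big\} + r \right\} \geq 1 - 2 e^{-cr} \qquad \text{for all } r > 0, $$
where $c, C > 0$ are universal constants.
\label{thm_conc}
\end{theorem}

The problem addressed here was raised by Klartag \cite{K_waist}. He proved that every convex body of volume one has a linear image of the same volume with $W_k \geq c^{n-k}$ for all $k$. He left open whether $c^{n-k}$ may be replaced by $c^k$, and pointed out that this would imply both Bourgain's hyperplane conjecture and the isoperimetric conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}. Both concern codimension one, and both have since been settled. The first was proved by Klartag and Lehec \cite{KL}, using a bound of Guan. For the second, see Bizeul, Klartag and Lehec \cite{BKL}, who build on a criterion of Song and Zhang, and Balasubramanian and Kasiviswanathan \cite{BK}.

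To our knowledge, no dimension-free bound was available for general convex bodies even for $k = 2$. Gromov's localization method, in the form of \cite[Theorem 1.2]{K_waist} applied after intersecting with a ball, gives the lower bound of Theorem \ref{thm_body} with $n/k$ in place of $\tau_{n,k}$. Waists of special bodies were studied by Akopyan and Karasev \cite{AK} and by Akopyan, Hubard and Karasev \cite{AHK}.

\smallskip We do not reach the bound $c^k$ for all bodies and all $k$: a factor $\tau_{n,k}^{k/2}$ remains. We do reach it for subgaussian bodies. If the isotropic vector $X$ satisfies $\EE \exp(\langle X, \theta \rangle^2 / \alpha^2) \leq 2$ for all unit vectors $\theta$, then $\tau_{n,k}$ may be replaced by $\alpha^2$ in Theorem \ref{thm_main}. The same holds in Theorem \ref{thm_body} when $X$ is uniform on an affine image of $K$.

\smallskip All of these statements come from a single one. For a probability measure $\mu$ on $\RR^n$, let $C_P(\mu)$ and $C_{LS}(\mu)$ be the least constants, possibly infinite, such that
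$$ Var_\mu(g) \leq C_P(\mu) \int |\nabla g|^2 d\mu, \qquad Ent_\mu(g^2) \leq 2 C_{LS}(\mu) \int |\nabla g|^2 d\mu $$
for all smooth, compactly-supported $g$.

\begin{theorem} Let $1 \leq k \leq n$, let $\mu$ be a log-concave probability measure on $\RR^n$, and set $\rho = \min \{ k \, C_P(\mu), C_{LS}(\mu) \}$. Then every continuous $f: \RR^n \to \RR^k$ has a fiber $M$ such that
$$ \mu \{ d_M \leq r \} \geq 4^{-k-1} \, Prob \{ 2 \sqrt{\rho} \, |Z| \leq r \} \qquad \text{for all } r > 0. $$
\label{thm_general}
\end{theorem}

The proof of Theorem \ref{thm_general} uses none of the recent results. To deduce the dimension-free bounds we insert the estimate of \cite{BKL} for $C_P$. The logarithmic bounds and the subgaussian case require, in addition, the logarithmic Sobolev inequality of \cite{OAI}. Both works are 2026 preprints, and their results are stated in Section \ref{sec2}.

\smallskip Here is an outline of the argument. By Brouwer's theorem, there is no way to choose, continuously in $t$, a point outside the fiber over $t$. We call a family of sets with this property a sweepout. Given a closed set $M$ and a time $S$, we define a new set $M'$. It consists of the points $y$ such that the Langevin diffusion of $\mu$, from any starting point, is as close to $M$ at time $S$ as Brownian motion in $\RR^k$ would be to a point at the same initial distance as $y$. The main step, in Section \ref{sec4}, is that this operation takes sweepouts to sweepouts. The reason is that a $k$-parameter family of points can be moved away from any critical point that has $k+1$ directions of escape, while at the other critical points the Cram\'er--Rao inequality and convexity give a differential inequality. This is explained in Section \ref{sec3}. If all fibers were small, a spectral gap would make them shrink geometrically under iteration, which a sweepout cannot do. Finally, in Section \ref{sec5} we find a convex subset of measure $e^{-Ck}$ on which $\mu$ is subgaussian at the scale $\sqrt{\log(en/k)}$.

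\smallskip Several ideas are borrowed. The operation $M \mapsto M'$ imitates the mean curvature flow in arbitrary codimension of Ambrosio and Soner \cite{AS}, together with Huisken's monotonicity formula \cite{huisken} and the thresholding scheme of Merriman, Bence and Osher \cite{MBO}. Minimax over sweepouts goes back to Almgren, and sweepouts were combined with mean curvature flow by Colding and Minicozzi \cite{CM}. Second-order information at minimax points appears in Lazer and Solimini \cite{LS} and in Fang and Ghoussoub \cite{FG}. We need no theorem from these works, and no geometric measure theory.

\smallskip The letters $c, C, C'$ denote positive universal constants whose values may change from line to line, except where other dependence is indicated. We use the convention $d_{\emptyset} \equiv \infty$.

\section{Background on log-concave measures and diffusions}
\label{sec2}

We quote three theorems. Let $\mu$ be a log-concave probability measure on $\RR^n$.

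\begin{enumerate}
\item[(A)] \cite[Theorem 1.1]{BKL} If $\mu$ is isotropic, then $C_P(\mu) \leq C$.
\item[(B)] \cite{OAI} If $\mu$ is centered and $\int \exp(\langle x, \theta \rangle^2 / \alpha^2) d\mu(x) \leq 2$ for all $\theta \in S^{n-1}$, then $C_{LS}(\mu) \leq C \alpha^2$.
\item[(C)] \cite{KL} If $\mu$ is isotropic, then its density is at most $C^n$.
\end{enumerate}

The other facts we need are classical, and may be found in \cite[Chapters 4 and 5]{BGL}. A $1$-Lipschitz function $F$ with $\int F d\mu = 0$ satisfies
\begin{equation}
\mu \{ |F| \geq r \} \leq 2 e^{-c r / \sqrt{C_P(\mu)}}, \qquad \mu \{ |F| \geq r \} \leq 2 e^{-r^2 / (2 C_{LS}(\mu))}.
\label{conc}
\end{equation}

Call $V: \RR^n \to \RR$ regular if it is smooth and convex and has a bounded Hessian. The Langevin diffusion of $V$, its semigroup and its generator are
$$ d\xi_s = -\nabla V(\xi_s) ds + \sqrt{2} \, dB_s, \qquad P_s h(x) = \EE [ h(\xi_s) \, | \, \xi_0 = x ], \qquad \cL = \Delta - \langle \nabla V, \nabla \rangle, $$
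where $B_s$ is a standard Brownian motion. By convexity, the law of $\xi_s$ given $\xi_0$ has $C_{LS} \leq 2s$. Hence, with $m_s(x) = \EE[\xi_s | \xi_0 = x]$,
\begin{equation}
\EE \left[ e^{\langle \theta, \xi_s - m_s(\xi_0) \rangle} \, \big| \, \xi_0 \right] \leq e^{s |\theta|^2} \qquad (\theta \in \RR^n).
\label{local}
\end{equation}
A probability measure $\mu$ with density $e^{-V}$ is called regular if $V$ is. In this case $\mu$ is invariant under $P_s$, and
\begin{equation}
Var_\mu(P_s h) \leq e^{-2s / C_P(\mu)} Var_\mu(h).
\label{gap}
\end{equation}
Moreover, by hypercontractivity,
\begin{equation}
\| P_s h \|_{L^2(\mu)} \leq \| h \|_{L^{4/3}(\mu)} \qquad \text{for } s \geq C_{LS}(\mu).
\label{hyper}
\end{equation}
Convolution with a gaussian of covariance $\eps \, Id$ turns any log-concave measure into a regular one, and increases $C_P$ and $C_{LS}$ by at most $\eps$.

\smallskip From now on $Y = [-1,1]^k$. Composing $f$ with a homeomorphism of $\RR^k$ onto the interior of $Y$ does not change its fibers, so we always assume that $f$ takes values in $Y$. A family $(M_t)_{t \in Y}$ of subsets of $\RR^n$ is called closed if $\{ (y,t) ; y \in M_t \}$ is closed in $\RR^n \times Y$. For such a family, $(x,t) \mapsto d_{M_t}(x)$ is lower semi-continuous. The next lemma allows us to work with regular measures.

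\begin{lemma} Let $(M_t)_{t \in Y}$ be a closed family, let $t_j \in Y$, and let $\mu_j \to \mu$ be weakly convergent probability measures. Then there exists $t \in Y$ such that
$$ \mu \{ d_{M_t} \leq r \} \geq \liminf_{j \to \infty} \mu_j \{ d_{M_{t_j}} \leq r \} \qquad \text{for all } r > 0. $$
\label{lem_limit}
\end{lemma}

\emph{Proof:} Along a subsequence, $t_j \to t$, and then $\mu_j \otimes \delta_{t_j} \to \mu \otimes \delta_t$ weakly. The set $\{ (x,t') ; d_{M_{t'}}(x) \leq r \}$ is closed, and the portmanteau theorem applies. \hfill $\square$

\smallskip A profile is a continuous, non-increasing function $\vphi: [0, \infty] \to [0,1]$ with $\vphi(0) > 0$ and $\vphi(\infty) = 0$. Its evolution under the $k$-dimensional heat equation is
$$ Q_s \vphi(r) = \EE \, \vphi \big( | r e_1 + \sqrt{2s} \, Z | \big), $$
where $e_1 \in \RR^k$ is the first coordinate vector. We have $Q_s Q_{s'} = Q_{s+s'}$, and $Q_s \vphi \to \vphi$ uniformly as $s \to 0$.

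\begin{lemma} Let $\vphi$ be a profile. Then there is a smooth function $\Phi$ on $(0, \infty) \times \RR$ with $\Phi(s, r^2/2) = Q_s \vphi(r)$, such that for $u \geq 0$,
\begin{equation}
\partial_u \Phi < 0 \qquad \text{and} \qquad \partial_s \Phi = 2u \, \partial_u^2 \Phi + k \, \partial_u \Phi.
\label{radial}
\end{equation}
In particular, $Q_s \vphi$ is a profile. Furthermore,
\begin{equation}
Q_s \vphi(r) \geq e^{-r^2/(4s)} \, Q_s \vphi(0).
\label{shift}
\end{equation}
\label{lem_profile}
\end{lemma}

\emph{Proof:} Writing out the gaussian integral and symmetrizing, we are led to
$$ \Phi(s,u) = \frac{e^{-u/(2s)}}{(4 \pi s)^{k/2}} \int_{\RR^k} \vphi(|z|) \, e^{-|z|^2/(4s)} \cosh \left( \frac{z_1 \sqrt{2u}}{2s} \right) dz. $$
This is smooth for all real $u$, because $\cosh \sqrt{w}$ is entire in $w$. The bound (\ref{shift}) follows from $\cosh \geq 1$. The equation in (\ref{radial}) is the heat equation for $z \mapsto \Phi(s, |z|^2/2)$. Finally, a non-central chi-square distribution is a Poisson mixture of central ones, so with $\lambda = u / (2s) \geq 0$,
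$$ \Phi = \sum_{j \geq 0} e^{-\lambda} \frac{\lambda^j}{j!} \, b_j, \qquad 2s \, \partial_u \Phi = \sum_{j \geq 0} e^{-\lambda} \frac{\lambda^j}{j!} \, (b_{j+1} - b_j). $$
Here $b_j = \EE \vphi(\sqrt{2s} \, \chi_{k+2j})$, and $\chi_m$ is the norm of a standard gaussian vector in $\RR^m$. The sequence $b_j$ is strictly decreasing, since $\vphi$ is non-increasing and not constant. \hfill $\square$

\section{Techniques from minimax theory}
\label{sec3}

A section is a continuous map $\gamma: Y \to \RR^n$. For a bounded function $F: \RR^n \times Y \to \RR$, define
$$ \val(F) = \sup_{\gamma} \, \inf_{t \in Y} F(\gamma(t), t), $$
the supremum being over all sections. Gradients and Hessians are always taken in the $\RR^n$-variable. We say that $(y,t)$ is an $\eps$-critical point of $F$ if $|\nabla F(y,t)| < \eps$ and at most $k$ eigenvalues of $\nabla^2 F(y,t)$ are greater than or equal to $\eps$. The following lemma is where the dimension of $Y$ enters.

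\begin{lemma} For any $B, \eps > 0$ there exists $\kappa > 0$ with the following property. Let $F(y,t)$ be smooth in $y$, with derivatives of orders $1,2,3$ bounded in norm by $B$, and with $\nabla F$ and $\nabla^2 F$ continuous on $\RR^n \times Y$. Then for every section $\gamma$ and every $\delta > 0$ there is a section $\tilde{\gamma}$ such that
\begin{enumerate}
\item[(i)] $F(\tilde{\gamma}(t), t) \geq F(\gamma(t), t) - \delta$ for all $t \in Y$;
\item[(ii)] $F(\tilde{\gamma}(t), t) \geq F(\gamma(t), t) - \delta + \kappa$ whenever $(\gamma(t), t)$ is not $\eps$-critical.
\end{enumerate}
\label{lem_deform}
\end{lemma}

\emph{Proof:} Let $p(t)$ and $H(t)$ be the gradient and the Hessian of $F$ at $(\gamma(t), t)$. Choose Lipschitz functions $\bar{p}$ and $\bar{H}$ on $Y$, with $\bar{H}$ symmetric, such that $|\bar{p} - p| \leq \delta/2$ and $\| \bar{H} - H \| \leq \eps/8$. Let $Y_0$ be the compact set of all $t$ for which $\bar{H}(t)$ has at least $k+1$ eigenvalues in $[\eps/2, \infty)$. Let $\Pi(t)$ be the positive part of the matrix $\bar{H}(t) - (\eps/4) Id$. It is a Lipschitz function of $t$, and for $t \in Y_0$ it has at least $k+1$ eigenvalues in $[\eps/4, \infty)$.

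We claim that for almost every $a \in \RR^n$ with $|a| \leq \delta/2$,
\begin{equation}
w(t) := \Pi(t) (\bar{p}(t) + a) \neq 0 \qquad \text{for all } t \in Y_0.
\label{generic}
\end{equation}
Indeed, for small $\zeta > 0$ the set $Y_0$ contains a $\zeta$-net of cardinality $O(\zeta^{-k})$. If (\ref{generic}) fails, then $|\Pi(t)(\bar{p}(t) + a)| = O(\zeta)$ for some $t$ in the net. For each $t$ in the net, this confines $a$ to a set of volume $O(\zeta^{k+1})$. The exceptional set therefore has volume $O(\zeta)$ for every $\zeta$, and the claim follows.

Fix such a vector $a$. Choose $m > 0$ with $|w| \geq m$ on $Y_0$, and set $v = w / \max \{ |w|, m \}$. Then $v$ is continuous, $|v| \leq 1$, and $|v| = 1$ on $Y_0$. Since $\Pi$ is positive semi-definite, $\langle \bar{p} + a, v \rangle \geq 0$. Since $v$ lies in the range of $\Pi$, also $\langle \bar{H} v, v \rangle \geq \eps |v|^2 / 4$. Consequently,
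$$ \langle p, v \rangle \geq -\delta, \qquad \langle H v, v \rangle \geq \eps |v|^2 / 8. $$
For $0 < r < 1$ put $\tilde{\gamma} = \gamma + r v + r^3 p$. By Taylor's theorem,
\begin{align*}
F(\tilde{\gamma}(t), t) - F(\gamma(t), t) \geq & -\delta + r^3 |p|^2 + \frac{\eps r^2}{16} |v|^2 \\
& - B \left( r^4 |v| |p| + r^6 |p|^2 + 4 r^3 |v|^2 + 4 B r^9 |p|^2 \right).
\end{align*}
If $r$ is small enough in terms of $B$ and $\eps$, the right-hand side is at least
$$ -\delta + r^3 |p|^2 / 2 + \eps r^2 |v|^2 / 32. $$
This proves (i). If $(\gamma(t), t)$ is not $\eps$-critical, then either $|p(t)| \geq \eps$ or $t \in Y_0$. Thus (ii) holds with $\kappa = \min \{ r^3 \eps^2 / 2, \, \eps r^2 / 32 \}$. \hfill $\square$

\smallskip The rest of this section is occupied by a comparison principle. The model to keep in mind is $V = 0$ and $u = d_M^2/2$ for an affine subspace $M$ of codimension $k$. In that case $\Delta u = k$ and $|\nabla u|^2 = 2u$.

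\begin{proposition} Let $A, S > 0$, and let $V$ be regular with $|\nabla V| \leq A$. Let $u_1, \ldots, u_m$ be continuous functions of $(s,x,t) \in [0,S] \times \RR^n \times Y$, of class $C^1$ in $s$ and $C^2$ in $x$. Assume that $|u_i|$, $|\partial_s u_i|$, $|\nabla u_i|$ and $\| \nabla^2 u_i \|$ are at most $A$, and that
\begin{equation}
\partial_s u_i \leq \cL u_i - k + A \left| \, |\nabla u_i|^2 - 2 u_i \right|.
\label{subsol}
\end{equation}
Denote
$$ U_s(y,t) = \max_{1 \leq i \leq m} \, \max_{x \in \RR^n} \left[ u_i(s,x,t) - \frac{|x-y|^2}{2} \right]. $$
If $\val(U_S) > 0$, then $\val(U_0) > 0$.
\label{prop_compare}
\end{proposition}

\emph{Proof:} We smooth the maximum. For $\beta \geq 2$ set
$$ \psi = \psi_i(x) = u_i(s,x,t) - \frac{|x-y|^2}{2}, \qquad \Psi_s(y,t) = \frac{1}{\beta} \log \sum_{i=1}^m \int_{\RR^n} e^{\beta \psi_i(x)} dx. $$
For fixed $(s,y,t)$, let $\EE$ denote expectation over the pair $(i,x)$, drawn with density proportional to $e^{\beta \psi_i(x)}$. We drop the index $i$ inside $\EE$. Differentiation gives
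\begin{equation}
\partial_s \Psi = \EE \, \partial_s u, \qquad \nabla \Psi = \EE (x - y), \qquad \nabla^2 \Psi = \beta \, Cov(x) - Id.
\label{derivs}
\end{equation}
In this proof constants may depend on $n, m$ and $A$, and $o(1)$ stands for a quantity that tends to zero as $\beta \to \infty$, uniformly in $(s,y,t)$.

\smallskip \emph{Step 1: Estimates valid at all points.} We have $|U| \leq A$ and $\sum_i \int e^{\psi_i} \leq C$. If the maximum defining $U$ is attained at $(i, x_0)$, then $\psi_i(x) \geq U - (A+1)|x - x_0|^2/2$. Hence
$$ c \beta^{-n/2} e^{\beta U} \leq \sum_i \int e^{\beta \psi_i} \leq C e^{\beta U}, \qquad \EE \, e^{(\beta - 1)(U - \psi)} \leq C \beta^{n/2}. $$
Since $\psi \leq U$, these bounds and Jensen's inequality yield
\begin{equation}
\Psi = U + o(1), \qquad \EE |\psi - \Psi| = o(1).
\label{laplace}
\end{equation}
Integration by parts in $x$ shows that
\begin{equation}
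\beta \, \EE |\nabla \psi|^2 = -\EE \Delta \psi = n - \EE \Delta u.
\label{fisher}
\end{equation}
In particular $\EE |\nabla \psi|^2 = o(1)$. From $\nabla \psi = \nabla u - (x-y)$ we get the identity $|\nabla u|^2 - 2u = \langle \nabla \psi, 2 \nabla u - \nabla \psi \rangle - 2 \psi$. Thus, by (\ref{laplace}),
\begin{equation}
\EE \left| \, |\nabla u|^2 - 2u \right| \leq 2 |\Psi| + o(1).
\label{nonlinear}
\end{equation}
The convexity of $V$ implies that $\langle \nabla V(x), x - y \rangle \geq \langle \nabla V(y), x - y \rangle$. Therefore, by (\ref{derivs}),
\begin{equation}
\EE \langle \nabla V(x), \nabla u \rangle \geq \langle \nabla V(y), \EE(x-y) \rangle - A \, \EE |\nabla \psi| \geq -A |\nabla \Psi| - o(1).
\label{drift}
\end{equation}

\smallskip \emph{Step 2: Critical points.} Put $\eps = 1/\beta$, and suppose that $(y,t)$ is a $2\eps$-critical point of $\Psi_s$. By (\ref{derivs}), there are $n-k$ orthonormal vectors $e$ with $\beta \, Var \langle x, e \rangle \leq 1 + 2\eps$. For each of them, integration by parts and the Cauchy--Schwarz inequality give
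$$ 1 = \left( \beta \, \EE \big[ \langle x - \EE x, e \rangle \, \partial_e \psi \big] \right)^2 \leq (1 + 2\eps) \, \beta \, \EE (\partial_e \psi)^2. $$
Summing over these vectors and using (\ref{fisher}), we obtain $\EE \Delta u \leq k + 2 n \eps$. We insert this bound, along with (\ref{nonlinear}) and (\ref{drift}), into the expectation of (\ref{subsol}). The conclusion is that
\begin{equation}
\partial_s \Psi \leq 2A |\Psi| + \eta \qquad \text{at all $2\eps$-critical points of $\Psi_s$},
\label{crit}
\end{equation}
where $\eta = \eta(\beta) > 0$ tends to zero as $\beta \to \infty$.

\smallskip \emph{Step 3: Moving a section backwards in time.} Fix $\beta$. The function $e^{\beta \Psi_s}$ is the convolution of a fixed gaussian with $\sum_i e^{\beta u_i}$. The latter sum is bounded between two positive constants and has a bounded $s$-derivative. It follows that $\Psi$, $\partial_s \Psi$ and their $y$-derivatives of any given order are bounded. Thus Lemma \ref{lem_deform} applies to $\Psi_s$, with a number $\kappa$ independent of $s$. Set
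$$ F_s = e^{-2As} \Psi_s - \eta s. $$
By (\ref{crit}), we have $\partial_s F_s \leq 0$ at every $2\eps$-critical point of $\Psi_s$ at which $F_s > 0$. Divide $[0,S]$ into intervals of equal length $\ell$, so short that the following two conditions hold. First, $\ell \sup |\partial_s F| \leq e^{-2AS} \kappa$. Second, every $\eps$-critical point of $\Psi_s$ is a $2\eps$-critical point of $\Psi_{s'}$ for all $s' \in [s, s+\ell]$.

Let $[s, s+\ell]$ be one of these intervals, and let $\gamma$ be a section with $F_{s+\ell}(\gamma(t), t) \geq b > 0$ for all $t$. Suppose that $(\gamma(t), t)$ is $\eps$-critical for $\Psi_s$. Then $s' \mapsto F_{s'}(\gamma(t), t)$ is non-increasing on $[s, s+\ell]$ wherever it is positive, and so $F_s(\gamma(t), t) \geq b$. For all other $t$ we still have $F_s(\gamma(t), t) \geq b - e^{-2AS} \kappa$. Lemma \ref{lem_deform}, applied to $\Psi_s$, now provides for every $\delta > 0$ a section with $F_s(\tilde{\gamma}(t), t) \geq b - \delta$ for all $t$.

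We have shown that $\val(F_s) \geq \val(F_{s+\ell})$ whenever the latter is positive. By (\ref{laplace}), $\val(F_S) = e^{-2AS} \val(U_S) + o(1)$, which is positive for large $\beta$. Induction over the intervals gives $\val(\Psi_0) \geq \val(F_S)$. Letting $\beta \to \infty$, we find that $\val(U_0) \geq e^{-2AS} \val(U_S) > 0$. \hfill $\square$

\section{Sweepouts under diffusion}
\label{sec4}

A sweepout is a closed family $(M_t)_{t \in Y}$ such that for every section $\gamma$ there exists $t \in Y$ with $\gamma(t) \in M_t$. The fibers of a continuous map $f: \RR^n \to Y$ form a sweepout, since $f \circ \gamma: Y \to Y$ has a fixed point by Brouwer's theorem.

Fix a regular $V$ and a time $S > 0$. For a closed set $M \subset \RR^n$, let $M'$ be the set of all $y \in \RR^n$ such that
\begin{equation}
Q_S \vphi(|x-y|) \leq P_S (\vphi \circ d_M)(x) \qquad \text{for all } x \in \RR^n \text{ and all profiles } \vphi.
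\label{prime}
\end{equation}
The set $M'$ is closed, and it may be empty. In either case, for every profile $\vphi$,
\begin{equation}
(Q_S \vphi) \circ d_{M'} \leq P_S (\vphi \circ d_M).
\label{evolve}
\end{equation}

\begin{proposition} If $(M_t)_{t \in Y}$ is a sweepout, then so is $(M_t')_{t \in Y}$.
\label{prop_sweep}
\end{proposition}

\emph{Proof:} For a profile $\vphi$, the function $(x,t) \mapsto \vphi(d_{M_t}(x))$ is bounded and upper semi-continuous. By Fatou's lemma, $P_S(\vphi \circ d_{M_t})(x)$ is upper semi-continuous in $t$. Hence $(M_t')$ is a closed family. Suppose, for a contradiction, that some section $\gamma$ satisfies $\gamma(t) \notin M_t'$ for all $t$.

\smallskip \emph{Step 1: Reduction to finitely many smooth functions.} For every $t$ there are a point $x$ and a profile $\vphi$ for which (\ref{prime}) fails with $M = M_t$ and $y = \gamma(t)$. It still fails if we replace $\vphi$ by $Q_a \vphi$ for a small $a > 0$, and then it also fails throughout a compact neighborhood of $t$. We thus obtain compact sets $Y_1, \ldots, Y_m$ covering $Y$, points $x_i$, and profiles $\vphi_i$ of the form $Q_{a} \vphi$, such that
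\begin{equation}
P_S [ h_i(\cdot, t) ](x_i) < Q_S \vphi_i(|x_i - \gamma(t)|) \qquad \text{for all } t \in Y_i,
\label{witness}
\end{equation}
where for the moment $h_i(x,t) = \vphi_i(d_{M_t}(x))$.

The Lipschitz functions
$$ h_{i,j}(x,t) = \sup_{x', t'} \big[ h_i(x', t') - j |x - x'| - j |t - t'| \big] $$
decrease to $h_i$ as $j \to \infty$. By monotone convergence and the compactness of $Y_i$, inequality (\ref{witness}) holds for $h_{i,j} + 3/j$ when $j$ is large. Mollify $h_{i,j} + 2/j$ in the variable $x$ at scale $j^{-2}$, and call the result $h_i$ from now on. Then (\ref{witness}) remains valid. The new $h_i$ is Lipschitz, lies between two positive constants, has bounded $x$-derivatives of each order, and satisfies
\begin{equation}
h_i(x,t) \geq \vphi_i(d_{M_t}(x)).
\label{majorant}
\end{equation}

Next, we may assume that the derivatives of $V$ of each positive order are bounded. To see this, for large $j$ let $V_j$ be the mollification at scale $1/j$ of the convex, $j$-Lipschitz function $x \mapsto \inf_z [V(z) + j|x-z|]$. Then $V_j$ has this property, and $\nabla V_j \to \nabla V$ locally uniformly. Let $\xi^j$ and $\xi$ be the diffusions of $V_j$ and $V$, started at $x_i$ and driven by the same Brownian motion. Since $\nabla V_j$ is monotone,
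$$ |\xi^j_S - \xi_S| \leq \int_0^S |\nabla V_j(\xi_s) - \nabla V(\xi_s)| \, ds \longrightarrow 0 \qquad \text{almost surely}. $$
The left-hand side of (\ref{witness}) therefore converges uniformly in $t$, and we may replace $V$ by $V_j$ for some large $j$.

\smallskip \emph{Step 2: A change of variables.} By Lemma \ref{lem_profile} and the form of $\vphi_i$, there is a smooth function $\Phi_i$ on $[0,S] \times \RR$ with $\Phi_i(s, r^2/2) = Q_s \vphi_i(r)$ that satisfies (\ref{radial}) for $u \geq 0$. By compactness, $\partial_u \Phi_i < 0$ also for $-\delta \leq u \leq 0$, for some $\delta > 0$. We modify $\Phi_i$ in the region $u < 0$ by replacing $\partial_u \Phi_i$ with $\chi \, \partial_u \Phi_i - (1 - \chi)$, where $\chi(u)$ is a smooth cutoff equal to one for $u \geq -\delta/2$ and to zero for $u \leq -\delta$. Now each $\Phi_i(s, \cdot)$ is a decreasing diffeomorphism of $\RR$ onto $(0, \infty)$. Define $u_i$ by
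$$ \Phi_i \big( s, u_i(s,x,t) \big) = P_s [ h_i(\cdot, t) ](x). $$
The right-hand side is continuous and lies between two positive constants. It solves $\partial_s w = \cL w$, and its first two $x$-derivatives are bounded, because the drift and the initial data have bounded derivatives. Thus $u_i$, $\partial_s u_i$, $\nabla u_i$ and $\nabla^2 u_i$ are bounded. Omitting the index and writing primes for $u$-derivatives, the chain rule gives
$$ \partial_s u = \cL u - k + \frac{\Phi''}{\Phi'} \left( |\nabla u|^2 - 2u \right) + \frac{2u \Phi'' + k \Phi' - \partial_s \Phi}{\Phi'}. $$
The last fraction is a smooth function of $(s,u)$ which vanishes for $u \geq 0$. On the range of $u$ it is therefore bounded by a constant times $\max \{ -u, 0 \}$, and $\max \{ -u, 0 \} \leq \big| |\nabla u|^2 - 2u \big|$. So the assumptions of Proposition \ref{prop_compare} hold for some $A$.

\smallskip \emph{Step 3: The contradiction.} Since $\Phi_i(S, \cdot)$ is decreasing, (\ref{witness}) says that the continuous function $u_i(S, x_i, t) - |x_i - \gamma(t)|^2/2$ is positive on $Y_i$. Hence $\val(U_S) > 0$. On the other hand, if $y \in M_t$, then (\ref{majorant}) gives $h_i(x,t) \geq \vphi_i(|x-y|)$. This means that $u_i(0,x,t) \leq |x-y|^2/2$ for all $i$ and $x$, that is, $U_0(y,t) \leq 0$. As $(M_t)$ is a sweepout, $\val(U_0) \leq 0$. This contradicts Proposition \ref{prop_compare}. \hfill $\square$

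\smallskip \emph{Remark.} Nothing is lost in Proposition \ref{prop_sweep}. Take $V = 0$ and $S = 1/2$, choose $t$ with $0 \in M_t'$, and put $x = 0$ in (\ref{prime}). The result is Gromov's sharp inequality (\ref{gauss}).

\medskip \emph{Proof of Theorem \ref{thm_general}:} By Lemma \ref{lem_limit} and convolution with a small gaussian, we may assume that $\mu$ is regular. We use its Langevin diffusion, with $S = 2\rho$. Define $M^0_t = f^{-1}(t)$ and $M^{j+1}_t = (M^j_t)'$. By Proposition \ref{prop_sweep}, each family $(M^j_t)_{t \in Y}$ is a sweepout. Set
$$ g_{j,t} = \exp \left( -\frac{d^2_{M^j_t}}{4S} \right), \qquad a_j(t) = \int_{\RR^n} g_{j,t} \, d\mu. $$
The profile $\vphi(r) = e^{-r^2/(4S)}$ satisfies $Q_S \vphi(r) = 2^{-k/2} e^{-r^2/(8S)}$. Squaring (\ref{evolve}) and integrating, we obtain
\begin{equation}
a_{j+1}(t) \leq 2^k \, \| P_S \, g_{j,t} \|_{L^2(\mu)}^2.
\label{recursion}
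\end{equation}
Recall that $0 \leq g_{j,t} \leq 1$. If $\rho = k \, C_P(\mu)$, then (\ref{gap}) and (\ref{recursion}) give $a_{j+1} \leq 2^k ( a_j^2 + e^{-4k} a_j )$. If $\rho = C_{LS}(\mu)$, then (\ref{hyper}) and (\ref{recursion}) give $a_{j+1} \leq 2^k a_j^{3/2}$. In both cases,
\begin{equation}
a_j(t) \leq 4^{-k-1} \quad \Longrightarrow \quad a_{j+1}(t) \leq a_j(t) / 2.
\label{halving}
\end{equation}

Suppose that $a_1(t) \leq 4^{-k-1}$ for all $t$. Then $a_j \to 0$ uniformly on $Y$, by (\ref{halving}). However, the zero section meets every sweepout. So for each $j$ there is a $t$ with $0 \in M^j_t$, and for this $t$ we have $a_j(t) \geq \int e^{-|x|^2/(4S)} d\mu(x) > 0$. This is a contradiction. Hence there exists $t$ with $a_1(t) > 4^{-k-1}$.

Let $M = f^{-1}(t)$ for this $t$. For any profile $\vphi$, the invariance of $\mu$, together with (\ref{evolve}) and (\ref{shift}), gives
$$ \int \vphi \circ d_M \, d\mu \geq \int (Q_S \vphi) \circ d_{M'} \, d\mu \geq a_1(t) \, Q_S \vphi(0) \geq 4^{-k-1} \, \EE \, \vphi(2 \sqrt{\rho} \, |Z|). $$
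It remains to let $\vphi$ decrease to the characteristic function of $[0,r]$. \hfill $\square$

\section{Subgaussian convex subsets}
\label{sec5}

An isotropic, log-concave measure may have exponential tails, in which case $C_{LS}$ is infinite. The next lemma removes the tails at a cost we can afford. For $k$ proportional to $n$ it is close to \cite[Theorem 1.5]{K_waist}. Its first step resembles the martingale comparison with a gaussian due to Eldan and Lehec \cite{EL}.

\begin{lemma} Let $1 \leq k \leq n$ and let $\mu$ be a regular, isotropic probability measure on $\RR^n$. Then there is a convex set $K$ with $\mu(K) = e^{-15k}$ such that the conditioned measure $\nu = \mu( \, \cdot \, | K)$ satisfies $C_{LS}(\nu) \leq C \log(en/k)$.
\label{lem_subset}
\end{lemma}

\emph{Proof:} We first construct a subgaussian measure dominated by $e^{15k} \mu$, and only then make it log-concave. Let $T = \frac{1}{2} C_P(\mu) \log(n/k)$ and $\alpha = T + 1$. By (A), $\alpha \leq C \log(en/k)$. Run the Langevin diffusion with $\xi_0$ distributed according to $\mu$. Applying (\ref{gap}) to the coordinate functions, we get
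$$ \EE |m_T(\xi_0)|^2 \leq n e^{-2T / C_P(\mu)} = k. $$
By Markov's inequality, the event $\{ |m_T(\xi_0)| \leq 2\sqrt{k}, \ |\xi_T| \leq 2\sqrt{n} \}$ has probability at least $1/2$. Let $\nu_0$ be the law of $\xi_T$ conditioned on this event. Then $\nu_0 \leq 2\mu$, and $\nu_0$ is supported in the ball $D = 2\sqrt{n} D^n$. By (\ref{local}),
\begin{equation}
\Lambda(\theta) := \log \int e^{\langle \theta, x \rangle} d\nu_0(x) \leq \log 2 + 2\sqrt{k} |\theta| + T |\theta|^2 \leq 2k + \alpha |\theta|^2.
\label{defect}
\end{equation}

We remove the term $2k$ by an exponential tilt. Let $\theta_0$ maximize $\Lambda(\theta) - 2\alpha |\theta|^2$. Comparison with $\theta = 0$ gives $\Lambda(\theta_0) \geq 2\alpha |\theta_0|^2 \geq 0$, and then (\ref{defect}) gives $\alpha |\theta_0|^2 \leq 2k$. Let $\nu_1$ have density $e^{\langle \theta_0, x \rangle - \Lambda(\theta_0)}$ with respect to $\nu_0$, and put $b = 4 \alpha \theta_0$. By the choice of $\theta_0$,
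\begin{equation}
\log \int e^{\langle \theta, x \rangle} d\nu_1(x) = \Lambda(\theta_0 + \theta) - \Lambda(\theta_0) \leq \langle b, \theta \rangle + 2\alpha |\theta|^2 \qquad (\theta \in \RR^n).
\label{tilted}
\end{equation}
For $\theta \in S^{n-1}$ write $\phi_\theta(x) = \exp( \langle x - b, \theta \rangle^2 / (16 \alpha) )$. Averaging the exponential of (\ref{tilted}) over gaussian multiples of $\theta$ shows that $\int \phi_\theta \, d\nu_1 \leq \sqrt{2}$. At $\theta = \theta_0$ the right-hand side of (\ref{tilted}) is at most $12k$, so $\nu_1 \{ \langle \theta_0, x \rangle > 13k \} \leq 1/2$. Let $\nu_2$ be $\nu_1$ conditioned on $\{ \langle \theta_0, x \rangle \leq 13k \}$. Then
\begin{equation}
\nu_2 \leq 4 e^{13k} \mu \leq e^{15k} \mu, \qquad \sup_{\theta \in S^{n-1}} \int \phi_\theta \, d\nu_2 \leq 3.
\label{feasible}
\end{equation}

Let $\mathcal N$ be the set of all probability measures $\nu$ on $D$ with $\nu \leq e^{15k} \mu$, and let $\mathcal P$ be the set of all probability measures on $S^{n-1}$. Both sets are convex and weakly compact. By the minimax theorem, the continuous bilinear function $(\nu, \pi) \mapsto \iint \phi_\theta(x) \, d\nu(x) \, d\pi(\theta)$ has a saddle point $(\nu, \pi)$, at which $\nu$ minimizes and $\pi$ maximizes. By (\ref{feasible}) its value is at most $3$, and so
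\begin{equation}
\sup_{\theta \in S^{n-1}} \int \phi_\theta \, d\nu \leq 3.
\label{subg}
\end{equation}
The measure $\nu$ minimizes over $\mathcal N$ the integral of $\phi = \int \phi_\theta \, d\pi(\theta)$. The function $\phi$ is convex, real-analytic and non-constant, so its level sets have measure zero. Hence the only minimizer is $e^{15k} \mu$ restricted to $K = D \cap \{ \phi \leq \lambda \}$, with $\lambda$ chosen so that $\mu(K) = e^{-15k}$. The set $K$ is convex, and thus $\nu$ is log-concave.

By (\ref{subg}) and Jensen's inequality, the barycenter of $\nu$ lies within distance $C \sqrt{\alpha}$ of $b$. After centering, $\nu$ therefore satisfies the hypothesis of (B) with parameter $C' \sqrt{\alpha}$. The lemma follows. \hfill $\square$

\medskip \emph{Proof of Theorem \ref{thm_main}:} Let $\mu$ be the law of $X$. Approximating $X$ by $(X + \eps G) / \sqrt{1 + \eps^2}$, with $G$ independent of $X$, and using Lemma \ref{lem_limit}, we may assume that $\mu$ is regular. If $\tau_{n,k} = k$, apply Theorem \ref{thm_general} to $\mu$ and use (A). Otherwise, apply it to the measure $\nu$ of Lemma \ref{lem_subset} and use $\mu \geq e^{-15k} \nu$. Either way we obtain a fiber $M$ with
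$$ \mu \{ d_M \leq r \} \geq c^k \, Prob \left\{ C \sqrt{\tau_{n,k}} \, |Z| \leq r \right\} \qquad \text{for all } r > 0. $$
The constant $C \geq 1$ may be absorbed into $c$, since $Prob \{ C |Z| \leq r \} \geq C^{-k} Prob \{ |Z| \leq r \}$. In the subgaussian case mentioned in Section \ref{sec1}, apply Theorem \ref{thm_general} and (B) to $\mu$ itself. \hfill $\square$

\medskip \emph{Proof of Theorem \ref{thm_body}:} After a rigid motion, $K = \Sigma K_0$, where $\Sigma$ is the diagonal matrix with entries $\sigma_1, \ldots, \sigma_n$ and the uniform distribution on $K_0$ is isotropic. Let $f: K \to \RR^k$ be continuous, and let $p: \RR^n \to K_0$ be the nearest-point map. Theorem \ref{thm_main} provides a fiber $M_0$ of $f \circ \Sigma \circ p$. The set $M = \Sigma p(M_0)$ is a fiber of $f$. Since $p$ is a contraction that fixes $K_0$, we have $d_{p(M_0)} \leq d_{M_0}$ on $K_0$. Thus, as $r \to 0$,
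\begin{equation}
Vol_n(M + r \Sigma D^n) \geq (1 - o(1)) \, c^k \, Vol_n(K) \, \frac{Vol_k(r D^k)}{(2 \pi \tau_{n,k})^{k/2}}.
\label{tube}
\end{equation}
Let $\mathcal E \subset \RR^k \times \{ 0 \}$ be the ellipsoid with semi-axes $\sigma_1, \ldots, \sigma_k$. Then $\Sigma D^n \subset \mathcal E + \sigma_k D^n$. Since $\mathcal E \supset \sigma_k D^k$, a comparison of volumes shows that a maximal $\sigma_k$-separated subset of $\mathcal E$ has at most $N = 3^k \sigma_1 \cdots \sigma_k / \sigma_k^k$ points. So $\Sigma D^n$ is covered by at most $N$ balls of radius $2\sigma_k$, and
$$ Vol_n(M + r \Sigma D^n) \leq N \cdot Vol_n(M + 2 r \sigma_k D^n). $$
Together with (\ref{tube}), this gives
$$ 6^k \sigma_1 \cdots \sigma_k \, Vol^*_{n-k}(M) \geq c^k (2 \pi \tau_{n,k})^{-k/2} \, Vol_n(K), $$
which is the lower bound. The same argument applies with $\alpha^2$ in place of $\tau_{n,k}$ in the subgaussian case.

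For the upper bound, project onto the first $k$ coordinates. The volume of a fiber is $Vol_n(K)$ times the value of the marginal density. This marginal is log-concave by Pr\'ekopa's theorem, so by (C) its density is at most $C^k / (\sigma_1 \cdots \sigma_k)$. Finally, if $Vol_n(K) = 1$ and all $\sigma_i$ equal $\sigma$, then the uniform density on $K_0$ is $\sigma^n$, and (C) gives $\sigma \leq C$. \hfill $\square$

\medskip \emph{Proof of Theorem \ref{thm_conc}:} As before, we may assume that the law $\mu$ of $X$ is regular. By (A) and (\ref{conc}), it suffices to find a fiber with $\EE d_M(X) \leq C \min \{ k, \sqrt{k \log(en)} \}$. The same two facts show that for $R, q > 0$,
\begin{equation}
\mu \{ d_M \leq R \} \geq q \quad \Longrightarrow \quad \EE d_M(X) \leq R + C \log(2/q).
\label{boost}
\end{equation}
Note that $Prob \{ |Z| \leq \sqrt{2k} \} \geq 1/2$. Theorem \ref{thm_main} thus gives a fiber with $\mu \{ d_M \leq 2k \} \geq c^k/2$. By (\ref{boost}), this fiber satisfies $\EE d_M(X) \leq Ck$.

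For the other bound, apply Lemma \ref{lem_subset} with $1$ in place of $k$. We obtain a log-concave probability measure $\nu \leq e^{15} \mu$ with $C_{LS}(\nu) \leq C \log(en)$. By Theorem \ref{thm_general}, some fiber satisfies $\nu \{ d_M \leq C \sqrt{k \log(en)} \} \geq c^k$. The second inequality in (\ref{conc}) improves this to $\nu \{ d_M \leq C' \sqrt{k \log(en)} \} \geq 1/2$. We conclude by using (\ref{boost}) with $q = e^{-15}/2$. \hfill $\square$

\medskip \emph{Remark.} The factor $\tau_{n,k}$ enters only through (\ref{halving}). It is the time we allow the diffusion in order to spread a set of measure $e^{-Ck}$ over a set that is $2^k$ times larger. Our estimate of this time applies to all sets of that measure, and makes no use of the fact that they come from a sweepout. We do not know whether $\tau_{n,k}$ can be replaced by a universal constant in general.

\begin{thebibliography}{99}
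\small

\bibitem{AHK} Akopyan, A., Hubard, A., Karasev, R., Lower and upper bounds for the waists of different spaces. Topol. Methods Nonlinear Anal. 53 (2019), 457--490.

\bibitem{AK} Akopyan, A., Karasev, R., A tight estimate for the waist of the ball. Bull. London Math. Soc. 49 (2017), 690--693.

\bibitem{AS} Ambrosio, L., Soner, H. M., Level set approach to mean curvature flow in arbitrary codimension. J. Differential Geom. 43 (1996), 693--737.

\bibitem{BGL} Bakry, D., Gentil, I., Ledoux, M., Analysis and geometry of Markov diffusion operators. Springer, 2014.

\bibitem{BK} Balasubramanian, K., Kasiviswanathan, S., A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. Preprint, arXiv:2610.07728 (2026).

\bibitem{BKL} Bizeul, P., Klartag, B., Lehec, J., Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. Preprint, arXiv:2610.05474 (2026).

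\bibitem{CM} Colding, T. H., Minicozzi, W. P., Width and mean curvature flow. Geom. Topol. 12 (2008), 2517--2535.

\bibitem{EL} Eldan, R., Lehec, J., Bounding the norm of a log-concave vector via thin-shell estimates. Geometric aspects of functional analysis, Lecture Notes in Math. 2116, Springer (2014), 107--122.

\bibitem{FG} Fang, G., Ghoussoub, N., Morse-type information on Palais--Smale sequences obtained by min-max principles. Comm. Pure Appl. Math. 47 (1994), 1595--1653.

\bibitem{gromov} Gromov, M., Isoperimetry of waists and concentration of maps. Geom. Funct. Anal. 13 (2003), 178--215.

\bibitem{huisken} Huisken, G., Asymptotic behavior for singularities of the mean curvature flow. J. Differential Geom. 31 (1990), 285--299.

\bibitem{KLS} Kannan, R., Lov\'asz, L., Simonovits, M., Isoperimetric problems for convex bodies and a localization lemma. Discrete Comput. Geom. 13 (1995), 541--559.

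\bibitem{K_clt} Klartag, B., A central limit theorem for convex sets. Invent. Math. 168 (2007), 91--131.

\bibitem{K_waist} Klartag, B., Convex geometry and waist inequalities. Geom. Funct. Anal. 27 (2017), 130--164.

\bibitem{KL} Klartag, B., Lehec, J., Affirmative resolution of Bourgain's slicing problem using Guan's bound. Geom. Funct. Anal. 35 (2025).

\bibitem{LS} Lazer, A. C., Solimini, S., Nontrivial solutions of operator equations and Morse indices of critical points of min-max type. Nonlinear Anal. 12 (1988), 761--775.

\bibitem{MBO} Merriman, B., Bence, J. K., Osher, S. J., Motion of multiple junctions: a level set approach. J. Comput. Phys. 112 (1994), 334--363.

\bibitem{OAI} OpenAI, A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint (September 2026), \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
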